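\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{The five-sphere is a Levi flat hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $S^5$ is a $C^\infty$ Levi flat hypersurface of a complex threefold; in particular it carries a Levi flat structure. More generally, a closed simply connected $5$-manifold is a smooth Levi flat hypersurface of a complex manifold if and only if its third integral Stiefel--Whitney class vanishes. The hypersurfaces constructed are real analytic outside two compact leaves, which are Inoue surfaces.
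\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a smooth real hypersurface in a complex manifold and set $\xi=TL\cap JTL$. The hypersurface is called Levi flat if its Levi form vanishes, that is, if $\xi$ is integrable. Forgetting the ambient manifold, one arrives at the notion of a Levi flat structure $(\xi,J)$: a smooth foliation of codimension one together with a smoothly varying complex structure on its leaves. A deformation theory for these structures was developed by de Bartolomeis and Iordan \cite{BI}.

Two existence questions underlie this theory: which closed manifolds carry a Levi flat structure, and which are Levi flat hypersurfaces? For $S^3$ the answers differ. The Reeb foliation is a Levi flat structure, but Barrett \cite{Ba} showed that it has no smooth realization in a complex surface, and Barrett and Inaba \cite{BaI} excluded all the other foliations of $S^3$.

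For the higher spheres even the first question is recalled as open in \cite{BI}. The foliation of Meersseman and Verjovsky \cite{MV}, intended for $S^5$, turned out to live on a manifold which is not simply connected. Della Sala \cite{DS} proved that it is not embeddable, and Koike and Ogawa \cite{KO} found local obstructions to embedding. Real analytic examples are ruled out by a theorem of Haefliger \cite{Ha}: every foliation of codimension one on a closed simply connected manifold has a nontrivial holonomy germ which is the identity on one side.

Here we answer both questions for simply connected manifolds of dimension five. We show that such a manifold, if closed, is a $C^\infty$ Levi flat hypersurface of a complex threefold exactly when $W_3=0$ (Theorem \ref{main}). This applies to $S^5$, so the theorem of Barrett and Inaba does not persist in dimension five. We also realize every finitely presented group as the fundamental group of a closed Levi flat hypersurface of any odd dimension at least five. The ambient manifolds are open. The case of $S^{2n+1}$, $n\geq3$, is not settled here.

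After recalling some known results, we produce in Section 3 the one-sided holonomy required by Haefliger's theorem. It appears along an Inoue surface \cite{In}, at which two different real analytic Levi flat hypersurfaces have contact of infinite order. We close them up with families of rational surfaces, using Arnold's linearization theorem as Koike and Uehara do in their gluing of K3 surfaces \cite{KU}.

The remaining topology is removed by round surgery in the sense of Asimov \cite{As}, which has to be carried out in the real analytic category. Each surgery leaves a hole along a closed transversal. In Sections 4 and 5 we close these holes by sending them into the ends of the leaves of Hirsch's foliation \cite{Hi}. This uses the wrinkling theorem of Eliashberg and Mishachev \cite{EM}. The idea of reducing all holes to a finite universal list comes from the work of Borman, Eliashberg and Murphy on contact structures \cite{BEM}. The surgeries are defined in Section 6 and performed in Section 7.

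\section{Analytic Levi flat structures}

Smooth means $C^\infty$ and analytic means real analytic. Homology has integer coefficients. Levi flat manifolds have dimension five.

\begin{definition}
A Levi flat structure is analytic if it is given by charts in $\C^2\times\R$ with analytic changes of coordinates $(f(z,t),h(t))$, $f$ being holomorphic in $z$. It is admissible if it is analytic outside finitely many compact leaves, each of which has a neighborhood admitting a smooth CR embedding as a hypersurface in a complex threefold, analytic off the leaf.
\end{definition}

\begin{lemma}\label{embed}
A closed admissible Levi flat manifold is a smooth hypersurface of a complex threefold.
\end{lemma}

\begin{proof}
The analytic part is a hypersurface in its complexification, whose germ is unique \cite{AF}. Along the boundary of a small tubular neighborhood of each exceptional leaf, this germ is therefore identified with that of the given threefold. Glue thin neighborhoods of the pieces by these identifications.
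\end{proof}

We use freely the approximation of smooth sections of analytic submersions by analytic ones \cite{Gr}, the relative and parametric Smale--Hirsch theorem \cite{Gv}, and the following three results.

\begin{theorem}[{\cite{Ar}, \cite[Section 8]{KU}}]\label{arnold}
Let $N$ be a line bundle of degree zero on an elliptic curve $E$ such that $-\log\operatorname{dist}(N^k,\mathcal O_E)=O(\log k)$ in $\operatorname{Pic}^0E$. In a holomorphic family of surfaces containing $E$ with normal bundle $N$, a neighborhood of $E$ is isomorphic to a neighborhood of the zero section of $N$. Locally on the base, the isomorphism depends holomorphically on the parameter.
\end{theorem}

\begin{definition}
A defect is a smooth family of maps $f_t:B_0\to\C^2$, where $B_0$ is a closed $4$-ball and $t$ runs in a compact interval $I$, such that $df_t$ is invertible near $\partial(B_0\times I)$ and extends from there to a field of real linear isomorphisms on $B_0\times I$.
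\end{definition}

\begin{theorem}[{\cite[Sections 1.5, 1.6 and 2.1]{EM}}]\label{wrinkle}
Let $D$ be a compact manifold with a foliation $\xi$ of dimension four, and let $F:\xi\to\C^2$ be a real trivialization. Suppose that, near a closed set $\mathcal K\supset\partial D$, $F$ is the leafwise differential of a map to $\C^2$. Then the germ of this map along $\mathcal K$ extends to a map $D\to\C^2$ which is a leafwise immersion except in finitely many disjoint foliated boxes $B_0\times I\subset D\setminus\mathcal K$, on which it is a defect. The boxes can be taken arbitrarily small.
\end{theorem}

In \cite{EM} the singularities are fibered wrinkles, with normal form $(x,\tau^3+3(t^2+|x|^2-1)\tau)$ near the unit ball in the variables $(t,x,\tau)$. These are defects, since the $\tau$-derivative of the last component can be replaced by a positive function.

\begin{theorem}[\cite{Sm}, \cite{Bd}]\label{barden}
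A closed simply connected $5$-manifold is determined up to diffeomorphism by $H_2$ and $w_2:H_2\to\Z/2$. If it is spin, then $H_2=\Z^k\oplus T\oplus T$ with $T$ finite. If $W_3=0$ and $w_2\neq0$, it is the connected sum of a spin manifold and the nontrivial $S^3$-bundle over $S^2$.
\end{theorem}

\section{Levi flat hypersurfaces with Inoue leaves}

\begin{notation}
Let $\lambda>1$ be the real root and $\mu$ a nonreal root of $X^3-X-1$. Set
\[
\Lambda=\{(P(\lambda),P(\mu)):P\in\Z[X]\},\quad G=\C^2/\Lambda,\quad m(w,z)=(\lambda w,\mu z),\quad u=\im w .
\]
\end{notation}

The group $\Lambda$ is a lattice in $\R\times\C$, so $G\cong T^3\times\R$, the last coordinate being $u$. The quotient $C=\{u>0\}/m$ is an Inoue surface, diffeomorphic to the mapping torus of $m$ on $T^3$. On $\Lambda$ we have $\det m=1$ and $\det(1-m)=-1$. Hence $1-m$ is invertible on $H_1(T^3)$ and on $H_2(T^3)$, and
\begin{equation}\label{homC}
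H_1(C)=\Z,\qquad H_2(C)=0 .
\end{equation}

Let $m$ act on $\mathbb{CP}_1$ by $s\mapsto s+\log\lambda$ and put $V=(\{u>0\}\times\mathbb{CP}_1)/m$. We identify $C$ with $\{s=\infty\}$. The function $h=\operatorname{Re}s-\log u$ is defined on $V\setminus C$. Consider the analytic Levi flat hypersurfaces
\[
A_0=\{\im s=0\},\qquad A=\{\im e^s=u,\ 0<\im s<\pi\}.
\]
The leaves of $A_0$ are the level sets of $s$, and those of $A$ are the level sets of the real multivalued function $y=w-e^s$. In the coordinates $(w,z,y)$,
\begin{equation}\label{susp}
A=(\{\im w>0\}\times\C\times\R)/(\Lambda\rtimes\langle m\rangle),
\end{equation}
where $c=(1,1)\in\Lambda$ acts on $y$ by $y\mapsto y+1$ and $m$ acts by $y\mapsto\lambda y$.

\begin{lemma}\label{flat}
Each of the two ends of $A$ can be joined along $C$ to the end $h\to-\infty$ of $A_0$, so as to form a smooth Levi flat hypersurface in a neighborhood of $C$ in $V$.
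\end{lemma}

\begin{proof}
The equation of $A$ reads $\sin(\im s)=e^{-h}$. Its ends are $\im s=\arcsin e^{-h}$ and $\im s=\pi-\arcsin e^{-h}$, with $h\to+\infty$. Translate the second one by $-i\pi$. Put $r=1/\operatorname{Re}s$, $\phi=\pm\arcsin(ue^{-1/r})$ for $r>0$, and $\phi=0$ for $r\leq0$. The function $\phi$ is smooth, and the union under consideration is parametrized by $1/s=r/(1+ir\phi)$. So it is a smooth hypersurface. Its Levi form vanishes for $r\ne0$, hence everywhere.
\end{proof}

\begin{remark}
The holonomy of the leaf $C$ along $c$ is trivial on the side of $A_0$ and nontrivial on the side of $A$.
\end{remark}

\begin{proposition}\label{fill}
For $k=7,8$ there is an analytic Levi flat manifold $M_k$ with the following properties:

i) its leaves are the simply connected fibers of a fibration over $\R/\Z\log\lambda$;

ii) outside a compact set it is the end $h\to-\infty$ of $A_0$, fibered by $s$;

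iii) $c_1(\xi)=0$, $H_2(M_8)=0$, and $H_2(M_7)=\Z$ is generated by a sphere in a leaf.
\end{proposition}

\begin{proof}
The coordinates $(z-w,e^{2\pi iw})$ identify $G$ with the complement of the zero section in a flat line bundle $N$ over an elliptic curve $E$. The zero section lies at $u=+\infty$. The multipliers of $N$ are $e^{2\pi i\lambda}$ and $e^{2\pi i\lambda^2}$, so Theorem \ref{arnold} applies, by Liouville's inequality.

Take a line bundle $\mathcal L$ of degree three on $E$ and points $p_1,\dots,p_9$ with $\mathcal L^3(-\sum p_i)\cong N$. Embed $E$ in $\mathbb{CP}_2$ by $\mathcal L$ and blow up the $p_i$ successively on the strict transforms of $E$. Choose also a germ of isomorphism, equal to the identity on $E$, from $N$ onto a neighborhood of $E$. It is unique up to a scalar, because $H^0(E,N^{-j})=0$ for $j>0$. By Theorem \ref{arnold} these data form a connected complex manifold $\mathcal B$. It carries a holomorphic family of surfaces $S_b$, and the end of $F_b=S_b\setminus E$ is identified with the end $u\to+\infty$ of $G$.

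The surface $F_b$ has trivial canonical bundle. It is simply connected, since the complement of a smooth cubic has cyclic fundamental group and the last exceptional curve kills the meridian. The exact sequence of the pair $(S_b,F_b)$ gives
\[
H_2(F_b)/H_2(T^3)=E^\perp/\Z E=E_8 .
\]
With the usual notation, the simple roots are $e_i-e_{i+1}$, $1\le i\leq7$, and $e_0-e_1-e_2-e_3$.

Call \emph{jump} a biholomorphism $\varphi:F_b\to F_{b'}$ which equals a power $g$ of $m$ on the ends. Every jump extends to an isomorphism of the families over neighborhoods of $b$ and $b'$, equal to $g$ on the ends. To see this, compactify the family near $b$ after changing the identification of its ends by $g$. This is a deformation of $S_{b'}$ containing $E$, and the nine contractions extend to it \cite{Ko}. We obtain a holomorphic germ $(\mathcal B,b)\to(\mathcal B,b')$ covered by isomorphisms. The germ obtained from $\varphi^{-1}$ is its inverse, because a point of $\mathcal B$ is determined by the surface, the identification of its end and the classes $e_i$.

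There are two kinds of jumps that we need. First, at a general $b$, a transposition of the points or a quadratic transformation gives a jump with $g=1$ inducing any prescribed simple reflection of $E_8$.

Second, let $F$ be the minimal resolution of $G/\pm1$. The involution exchanges the two sections at infinity of the ruled surface compactifying $G$. Thus $F$ has one end, and $F\cup E$ is a rational surface $S$. The form $dw\wedge dz$ shows that $E$ is anticanonical, so $K_S^2=0$. Since $E$ is irreducible, $S$ is a blow-up of $\mathbb F_0$, $\mathbb F_1$ or $\mathbb F_2$ at points of $E$. Therefore it is a blow-up of $\mathbb{CP}_2$ at nine points of a cubic, possibly infinitely near. So $F=F_{b_0}$ for some $b_0$, and $m$ induces a jump from $F_{b_0}$ to itself.

Choose a path in $\mathcal B$, parametrized by $s\in[0,\log\lambda]$, which starts and ends at $b_0$ and is interrupted by jumps of the first kind. Close it up by the jump $m$. Gluing neighborhoods of the pieces of its graph by the extended jumps, we get an analytic submersion onto the circle with a smooth section. Replace this section by an analytic one and pull back the family. The result satisfies i) and ii). Its monodromy on $E_8$ can be any isometry $\gamma$, because the simple reflections generate the isometry group.

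Take for $\gamma$ the product of the reflections in $k$ distinct simple roots $\alpha_1,\dots,\alpha_k$. The coefficients of $(\gamma-1)v$ on the $\alpha_i$ are a unitriangular transform of the numbers $\langle v,\alpha_i\rangle$, which are arbitrary integers. So $\operatorname{coker}(\gamma-1)=\Z^{8-k}$. As $m-1$ is invertible on $H_2(T^3)$, the Wang sequence identifies this cokernel with $H_2(M_k)$. Its elements are spherical in the fiber, by the Hurewicz theorem. Finally $c_1(\xi)=0$, because $H^2(M_k)$ injects into the cohomology of the fiber.
\end{proof}

\begin{corollary}\label{start}
There are closed Levi flat manifolds $L'$ and $L''$ with $c_1(\xi)=0$ such that:

i) $L'$ is admissible, analytic outside two copies of $C$, and contains $A$; moreover $\pi_1(L')=\Z$ is generated by $m$, the loop $c$ is null-homotopic, and $H_2(L')=0$;

ii) $L''$ is analytic and its leaves are the simply connected fibers of a fibration over a circle; moreover $H_2(L'')=\Z$ is generated by a sphere in a leaf.
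\end{corollary}

\begin{proof}
For $L'$, attach a copy of $M_8$ to each end of $A$ by Lemma \ref{flat}. For $L''$, take $R$ large and remove $\{ue^{-s}\geq2R/3\}$ from $M_7$ and from $M_8$. Glue the remaining parts along $\{R/3<ue^{-s}<2R/3\}$ by
\[
(w,z,s)\mapsto(iRe^s-w,-z,s),
\]
which commutes with $m$. The assertions follow from (\ref{homC}) and the theorems of van Kampen and Mayer--Vietoris.
\end{proof}

\section{Plugs}

An affine structure on a $4$-manifold will mean an atlas with values in $\C^2$ and complex affine changes of coordinates. An immersion in $\C^2$ induces such a structure. We write $\C^2=\R^3\times\R$, with $(x,v)=(x_1+ix_2,x_3+iv)$.

Fix a smooth radial function $\beta:\R^3\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\geq2$. Fix a smooth $\chi:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Put $\kappa=18^3$, $\varepsilon=1/(20\kappa)$, $K=\kappa+3$ and
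\[
Y=\{|x|\leq3\}\times[0,1]\ \subset\ Q=\{|x|\le4\}\times[-K,K].
\]
Let $Z\subset\inte Y$ be a smooth convex body containing the support of $\beta(x)\chi'(s)$ in its interior.

Consider the functions $\{|x|\le3\}\to[-\kappa,0]$ with Lipschitz constant at most $2\kappa\operatorname{Lip}\beta$. By Ascoli's theorem there are finitely many smooth functions $g_k$, with values in $[-\kappa,0]$, such that each of the former is at uniform distance less than $\varepsilon$ from some $g_k$. On $Y$ set
\[
\omega_k(x,s)=g_k(x)+\varepsilon s-\beta(x)\chi(s).
\]
Extend $\omega_k$ to $Q$ so that $\omega_k=s$ near $\partial Q$ and $\partial_s\omega_k>0$ outside $\inte Z$.

\begin{definition}
The plug of type $k$ is the immersion $p_k(x,s)=(x,\omega_k(x,s))$ of $Q\setminus\inte Z$ in $Q$. Let $\iota$ be an embedding of $Q$ in the domain of an immersion $f$. Inserting the plug along $\iota$ means removing $\iota(\inte Z)$ and replacing $f\circ\iota$ by $f\circ\iota\circ p_k$.
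\end{definition}

What matters is that the list of types is finite and is fixed once and for all.

For $\psi:Q\to\C^2$, let $\alpha$ be the complex affine map with $\alpha(0)=\psi(0)$ whose linear part is the complex linear part of $d\psi(0)$. We call $\psi$ \emph{almost affine} if $\alpha$ is invertible and $\|d(\alpha^{-1}\psi)-\mathrm{Id}\|<\delta$ on $Q$. Fix a cut-off function $\varpi$, equal to $0$ near $Z$ and to $1$ near $Q\setminus\inte Y$. We choose $\delta$ so small that
\begin{equation}\label{straight}
\alpha\circ p_k+\varpi\,(\psi\circ p_k-\alpha\circ p_k)
\end{equation}
is an immersion of $Q\setminus\inte Z$ for all $k$ and all almost affine $\psi$.

\begin{lemma}\label{block}
Put $s_0=3K\kappa$. Endow $S^3$ with a metric from a given compact family and let $r>0$ be small. There are disjoint embeddings
\[
\iota_j:Q\to S^3\times(0,s_0),\qquad \iota_j(x,s)=(\exp_{x_j}(rx),s_j+s),
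\]
in which the orthonormal frames at the points $x_j$ may be chosen freely, types $k_j$, and a smooth family of functions $v^\theta$, $0\le\theta\le1$, on $(S^3\times[0,s_0])\setminus\bigcup\iota_j(\inte Z)$, such that:

i) $\partial_sv^\theta>0$, $|v^\theta|\le s_0$, $v^\theta$ depends only on $s$ near both ends, and $v^\theta=0$ for $s=0$;

ii) $v^\theta\circ\iota_j-\omega_{k_j}$ is constant on $Y\setminus\inte Z$;

iii) $v^0\circ\iota_j=s_j+\omega_{k_j}$, and $v^0=s$ outside the $\iota_j(Q)$;

iv) $v^1=-1/2$ for $s=s_0$.
\end{lemma}

\begin{proof}
Let $\{x_j\}$ be a maximal $r$-separated set. By volume comparison it can be colored with colors $1,\dots,\kappa$ so that points of the same color are more than $8r$ apart. For $x_j$ of color $i$ put $s_j=3K(i-\frac12)$. Let $\beta_j$ be the function $\beta$ in the chart $x\mapsto\exp_{x_j}(rx)$, and let $b_i$ be minus the sum of the $\beta_j$ of color less than $i$. Then $b_1=0$ and $b_{\kappa+1}\le-1$. For $x_j$ of color $i$, choose $k_j$ such that $|b_i-g_{k_j}|<\varepsilon$ in this chart.

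We prescribe $v^1=b_i+5\varepsilon(i-1)$ on $s=3K(i-1)$ for $1\le i\le\kappa$, and $v^1=-1/2$ on $s=s_0$. On the cylinders $\iota_j(Y)$ of color $i$ we prescribe $v^1=\omega_{k_j}+5\varepsilon(i-1)+2\varepsilon$. The value on the bottom of such a cylinder is greater than $b_i+5\varepsilon(i-1)$. The value on its top is less than $b_{i+1}+5\varepsilon i$, and $b_{\kappa+1}+5\varepsilon\kappa<-1/2$. So these data can be interpolated increasingly along each vertical line. A partition of unity on $S^3$ gives $v^1$. Define $v^0$ by iii) and put $v^\theta=(1-\theta)v^0+\theta v^1$.
\end{proof}

The next proposition says that a defect can be absorbed by finitely many plugs.

\begin{proposition}\label{absorb}
For every defect $f_t:B_0\to\C^2$, $t\in I$, there is a finite sequence of types $k_1,\dots,k_n$ with the following property. Let $B$ be a ball containing $B_0$ in its interior, and extend $f_t$ to $B$ as an immersion outside $B_0$. Let $\iota_{i,t}:Q\to\inte B\setminus B_0$ be smooth families of disjoint embeddings such that the $f_t\circ\iota_{i,t}$ are complex affine, and insert the plug of type $k_i$ along $\iota_{i,t}$. Then there is a smooth family of affine structures on $B\setminus\bigcup\iota_{i,t}(\inte Z)$ which agrees with the one induced by the resulting map near $\partial B$, near the spheres $\iota_{i,t}(\partial Z)$, and for $t$ near $\partial I$.
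\end{proposition}

\begin{proof}
1) Remove from $B_0$ a small ball close to its boundary and identify the rest with $S^3\times[0,1]$. By the Smale--Hirsch theorem there is a family of immersions $\sigma_{t,\tau}:S^3\to\C^2$ equal to $f_t(\cdot,\tau)$ near the boundary of $I\times[0,1]$. Let $\mathbf n$ be the unit normal for which $a=\langle\partial_\tau\sigma,\mathbf n\rangle$ is positive near this boundary. There are constants $a_0,a_1,\eta>0$ and a compact interval $I'\subset\inte I$ such that $a\geq-a_1$ everywhere, and $a\geq a_0$ if $t\notin I'$ or $\tau\notin(2\eta,1-2\eta)$.

The map $\Phi_{t,\tau}(x,v)=\sigma_{t,\tau}(x)+v\mathbf n$ is an immersion for small $|v|$. Given a path $(\tau(s),v(s))$ with $|v|$ small, the map $\Phi_{t,\tau(s)}(x,v(s))$ is an immersion as soon as
\begin{equation}\label{pos}
v'+a\tau'>0,
\end{equation}
since this is the normal component of its $s$-derivative. This condition is convex, so corners of paths can be rounded.

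2) Cover $I'$ by the interiors of finitely many short intervals $I_l\subset\inte I$. Then take $r$ small and a subdivision $(\tau_i)$ of $[2\eta,1-2\eta]$ with steps less than $r/(2a_1)$. To each $l$ and each $\tau_i$ except the last we attach a \emph{block}. For this we apply Lemma \ref{block} to the metric induced by $\sigma_{t,\tau_i}$ at the midpoint of $I_l$, with frames that $\mathbf n$ completes to unitary frames. The block is the map
\[
(x,s)\mapsto\Phi_{t,\tau_i}\bigl(x,v_*(t)+rv_t(x,s)\bigr),
\]
where the starting level $v_*(t)$ is specified below.

For $t\notin I_l$ we take $v_t=\varepsilon's$, with $\varepsilon'>0$ so small that the sum of the numbers $\varepsilon's_0$ over all blocks is less than $1$. Shortly after $t$ enters $I_l$, we increase $v_t$ to $s$, pass to $v^0$, and deform $v^0$ to $v^1$ through the $v^\theta$. Shortly before $t$ leaves $I_l$, we reverse these operations. The passage from $s$ to $v^0$ is the insertion of plugs; it is discontinuous for the moment. We give the transitions of the different blocks disjoint time intervals, so close to the ends of the $I_l$ that for each $t\in I'$ and each $i$ some block at $\tau_i$ has $\theta=1$. A block without plugs is assigned $\theta=0$.

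For each $t$ we now form a path in the $(\tau,v)$-plane. Go horizontally from $(0,0)$ to $(2\eta,0)$. At $\tau_i$, run through the blocks one after the other, each starting at the level where the preceding piece ends. Then go to $\tau_{i+1}$ along a segment which rises by $\frac r2\sum\theta$, the sum being over the blocks at $\tau_i$. Having reached $\tau=1-2\eta$, go straight to $(1-\eta,0)$ and then to $(1,0)$.

A block with $\theta=1$ descends by $r/2$, which the following segment restores, and at most one block is in transition at any time. So the level is $O(r)$ throughout. The rising segments satisfy (\ref{pos}): for $t\in I'$ their slope exceeds $a_1$, and for $t\notin I'$ we have $a\geq a_0$. The segment ending at $(1-\eta,0)$ satisfies it for small $r$. Near $\partial I$ there are no plugs, and by convexity we can deform the path to the horizontal one.

We have replaced $f_t$ by immersions $f'_t$, defined outside the removed balls and unchanged near $\partial(B_0\times I)$. On each cylinder $\iota_j(Y)$ in use, $f'_t\circ\iota_j=\psi\circ p_{k_j}$ with
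\[
\psi(x,v)=\Phi_{t,\tau_i}(\exp_{x_j}(rx),v_j(t)+rv),\qquad v_j(t)=O(r).
\]
If the $I_l$ are short enough and $r$ is small enough, $r^{-1}d\psi$ is uniformly close to a unitary map. So $\psi$ is almost affine. Let $k_1,\dots,k_n$ be the types of all the plugs in all the blocks.

3) Instead of creating a plug when it is needed, we bring in the corresponding one from $\iota_{i,t}(Q)$. While the block is in the state $v_t=s$, shrink this plug by a homothety. Move it through complex affine embeddings along an arc avoiding the other plugs. Then expand it to its place through almost affine embeddings; this is possible because almost affineness is preserved by homotheties of $Q$ and by linear interpolation between $\psi$ and $\alpha$. We treat the plugs one after the other and return them in the same way. The family is now smooth in $t$. After the correction (\ref{straight}), its affine structure near each copy of $\partial Z$ is exactly the one induced by $p_{k_i}$.

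The moving cylinders and the $\iota_{i,t}|_Y$ are two paths with the same ends in the space of $n$ disjoint oriented embeddings of a ball in $\inte B$. This space has fundamental group $(\Z/2)^n$. Since $\pi_1U(2)\to\pi_1SO(4)$ is onto, we can make the paths homotopic by rotating some plugs on their way. By isotopy extension, one path is carried to the other by a family of diffeomorphisms of $B$ equal to the identity near $\partial(B\times I)$. Pulling back by this family finishes the proof.
\end{proof}

\section{Holes and the Hirsch foliation}

\begin{definition}
Let $\nu$ be an immersion in $\C^2$ of a neighborhood of the unit sphere $\{|q|=1\}\subset\R^4$. It induces a product Levi flat structure near $S^1\times S^3\subset S^1\times\R^4$. A hole of type $\nu$ is a boundary component of a Levi flat manifold along which the structure is analytic and isomorphic to this one, the manifold lying on the side $|q|\leq1$.
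\end{definition}

Let $\mathcal V=(\R/\Z)\times B^4$, where $B^4$ is the closed unit ball of $\C^2$, and consider the embedding
\[
\mathsf h:\mathcal V\to\mathcal V,\qquad \mathsf h(t,p)=\left(2t,\ \tfrac12(e^{2\pi it},0)+\tfrac14p\right).
\]
The fiber $P_t$ of $\mathcal P=\mathcal V\setminus\inte\mathsf h(\mathcal V)$ is a ball with two balls removed. Identifying the two boundary components of $\mathcal P$ by $\mathsf h$, we get a closed analytic Levi flat manifold $\mathcal H$. The outer boundary $\Sigma_t$ of $P_t$ is an inner boundary of $P_{2t}$.

We have $\pi_1(\mathcal H)=\langle d,e\mid ede^{-1}=d^2\rangle$, where $e$ is a loop in the leaf $t=0$ crossing $\Sigma_0$ once. So $e$ normally generates $\pi_1(\mathcal H)$. By Mayer--Vietoris, $\mathcal H$ has the homology of $S^1\times S^4$.

Near $e$ there are coordinates $(x,\tau,t)\in\R^3\times\R\times\R$, modulo $(x,\tau,t)\sim(x,\tau+1,2t)$, with leaves $t=\mathrm{const}$. Put $\rho=2^{-\tau}t$. For small $\rho_0>0$, the circles $e_\pm=\{x=0,\ \rho=\pm\rho_0\}$ are closed transversals homotopic to $e$. Let $q$ be a large positive multiple of $(x,\rho_0-|\rho|)$, and let $D$ be the complement in $\mathcal H$ of the two tubes $\{|q|<1\}$.

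\begin{proposition}\label{twin}
For every $\nu$, the manifold $D$ has an analytic Levi flat structure which is isomorphic, along each of its two boundary components, to the product structure induced by $\nu$, with $D$ on the side $|q|\geq1$.
\end{proposition}

\begin{proof}
We may assume that $\nu$ preserves orientation.

1) Choose a large integer $j_0$ and, for the types $k$ of plugs, distinct odd multiples $t_k$ of $2^{-j_0}$ in $(\frac13,\frac23)$. Let $I_k\subset(\frac13,\frac23)$ be a closed interval centered at $t_k$, of radius less than $2^{-j_0-1}$. For $t\in I_k$, identify a thin shell around $\Sigma_t$ radially with $Q\setminus\inte Z$, with $\partial Z$ on the side of $P_t$. Set $f=p_k$ on these shells and $f=\nu(q)$ near $\partial D$.

We claim that the leafwise differential of $f$ extends to a trivialization of $\xi$ on $D$. The constant frame of $\C^2$, rescaled by a positive function, gives a trivialization $\Theta$ on $\mathcal H$. On the shells, $df$ is homotopic to $\Theta$, because $p_k$ is the identity near $\partial Q$. As $\pi_1SO(3)\to\pi_1SO(4)$ is onto, we may choose the coordinates $x$ so that $d(x,\tau)$ is homotopic to $\Theta$. Then $dq$ is homotopic to $\Theta$ near both tubes.

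It remains to extend $q:\partial D\to S^3$ to a map $\pi:D\to S^3$ which is constant outside a neighborhood $\{|x|\le\rho_1,\ |\rho|\le\rho_1\}$ of $e$. Indeed, $(d\nu\circ\pi)\Theta$ will then have the required homotopy class along $\partial D$ and the shells. Consider the half $\rho\geq0$ of this box in the $(x,\rho)$-space. The union of its faces other than $\rho=0$ is contractible. So $q/|q|$ can be deformed, away from the tube, to be constant on these faces. Extending evenly in $\rho$, we obtain $\pi$.

By Theorem \ref{wrinkle}, $f$ extends to a leafwise immersion of $D$ with finitely many small defects.

2) We connect each defect $B_0\times I$ along the leaves to the plugs that Proposition \ref{absorb} asks for. Being small, the defect can be joined, without meeting the shells, to a family of fibers $P_t$ with $t$ in a subinterval of $(-0.6,0.6)$. Crossing an inner boundary replaces $t$ by $t/2$ or by $(t+1)/2$, at our choice. Apply $t\mapsto t/2$ many times, then $t\mapsto(t+1)/2$ once, then $t\mapsto t/2$ a large number $j$ of times, and finally $t\mapsto t_k+2^{-j_0}t$, which takes $j_0$ crossings.

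All spheres $\Sigma_t$ met before the last one have $t\in(-\frac13,\frac13)$ or $t$ very close to a multiple of $2^{1-j_0}$. So they carry no shell. The last one carries a shell of type $k$, and we stop on $\partial Q$. Its parameter runs in an interval as close as we wish to the point $t_k+2^{-j_0-j-1}\in I_k$. We use a different $j$ for every plug of every defect, so that these intervals are disjoint.

The leaves have dimension four. By general position, our one-parameter families of arcs can therefore be made embedded, disjoint, and disjoint from the defects, the shells and the tubes around $e_\pm$, except at their ends. For each defect, take a neighborhood of its union with its arcs and its shells. This is a family over $I$ of balls with plugs inserted, as in Proposition \ref{absorb}, and these regions are disjoint. That proposition replaces the defect by affine structures, without changing the structure near the boundary of the region. Thus $D$ has a smooth leafwise affine structure, induced by $\nu$ near $\partial D$.

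3) This structure is given by a bundle with fiber $\C^2$, whose transition functions are complex affine and locally constant on the leaves, together with a section which is a leafwise immersion. The bundle is trivialized near $\partial D$, so it extends to $\mathcal H$. The $P_t$ are simply connected and the affine group is connected. Hence the bundle is trivial over $\mathcal P$, compatibly with its leafwise flat structure, and it is defined by a single loop in the affine group along $\bigcup\Sigma_t$.

Replace this loop by a close analytic one, and then the section by a close analytic section. It remains a leafwise immersion, so it defines an analytic Levi flat structure. Over each tube the new bundle has a leafwise flat analytic trivialization close to the old one. There the new section is $C^1$-close to $\nu$. By the inverse function theorem it equals $\nu$ after a small leafwise diffeomorphism of a collar. Moving $\partial D$ accordingly, we get the required boundary germs.
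\end{proof}

\begin{definition}
A homology tube is a compact $5$-manifold $U$ with boundary $S^1\times S^3$ such that the inclusion $S^1\times\{*\}\to U$ is a homology equivalence and normally generates $\pi_1(U)$. A hole is closable if the structure extends analytically over a homology tube attached to it.
\end{definition}

\begin{remark}\label{tube}
The identity of $\partial U$ extends to a homology equivalence $U\to S^1\times B^4$. So replacing a tube $S^1\times B^4$ in a $5$-manifold by $U$ changes neither the homology nor $w_2$. Nor does it change the quotient of the fundamental group by the normal closure of the core circle.
\end{remark}

\begin{corollary}\label{close}
If some analytic Levi flat homology tube $U$ has a hole of type $\nu$ as its boundary, then every hole of type $\nu$ is closable.
\end{corollary}

\begin{proof}
Take the structure of Proposition \ref{twin} on $D$. Glue one boundary component to the given hole and the other to $U$. The complement of a tube around $e_+$ in $\mathcal H$ is a homology tube, and by Remark \ref{tube} so is $D\cup U$.
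\end{proof}

\section{Round surgery}

\begin{definition}
A perforated manifold is a closed foliated $5$-manifold with finitely many disjoint tubes $S^1\times B^4$, foliated by balls, and an admissible Levi flat structure on their complement, such that the holes are closable and $\det_\C\xi$ is trivial.
\end{definition}

For $j=0,1$, we call a map from $S^1\times S^j$ to the analytic part \emph{foliated} if it sends each component of $\{t\}\times S^j$ into a leaf and if $t$ is a local analytic transverse coordinate. By general position and approximation, it is leafwise homotopic to an analytic foliated embedding. A \emph{round $j$-surgery} along this embedding replaces a neighborhood $S^1\times S^j\times B^{4-j}$ by $S^1\times B^{j+1}\times S^{3-j}$, foliated by the level sets of $t$. Up to homotopy, its trace is obtained by attaching a $(j+1)$-cell and a $(j+2)$-cell. For $j=1$, the boundary of the $3$-cell is the class of the torus.

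\begin{proposition}\label{surgery}
For a suitable framing, a round $0$- or $1$-surgery on a perforated manifold gives a perforated manifold with the same exceptional leaves.
\end{proposition}

\begin{proof}
For $j=1$, let $\dot\ell$ be the tangent vector to the circles $\{t\}\times S^1$. Choose an analytic section $\eta$ of $\xi$ along the torus which is $\C$-independent of $\dot\ell$. Using the leafwise exponential of an analytic metric, form the map $(t,z_1,z_2)\mapsto\exp(z_2\eta(t,z_1))$ for $|z_1|=1$ and $z_2$ real. Extend it holomorphically in $(z_1,z_2)$. This gives an analytic CR chart around $S^1\times O$, where $O\subset\C^2$ is a thin standard neighborhood of the unit circle of $\C\times\{0\}$. For $j=0$, an analytic frame along the two circles gives such a chart in the same way, $O$ being two balls. We choose $\eta$, or the frame, so that $\partial_{z_1}\wedge\partial_{z_2}$ is homotopic to a fixed trivialization of $\det_\C\xi$.

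Remove $S^1\times\inte O$ and attach the product of $S^1$ with a $(j+1)$-handle along a parallel copy of $S^j$ in $\partial O$. The new boundary is $S^1\times S^3$. The coordinates $(z_1,z_2)$ extend to an immersion of the handle in $\C^2$, independent of $t$. Indeed, for $j=1$ the only obstruction lies in $\pi_1SO(4)$, and it is removed by the choice of the framing. So the analytic structure and the trivialization extend, and we obtain a hole whose type $\nu$ depends only on $O$. Filling it with a tube gives the round surgery.

To see that this hole is closable, perform the same operation, with the same $O$, on a model. For $j=0$, take two copies of $\mathcal H$ and their transversals $e_+$. For $j=1$, take the product of $S^1$ with a Hopf surface diffeomorphic to $S^1\times S^3$, and a loop generating the fundamental group of this surface. In both cases the surgery yields a homology $S^1\times S^4$ whose fundamental group is normally generated by the core of the new tube. The complement of this tube is a homology tube with a hole of type $\nu$, and Corollary \ref{close} applies.
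\end{proof}

We shall find foliated tori as follows.

\begin{definition}
Let $\mathcal T$ be a line or a circle transverse to the foliation. A move on $\mathcal T$ is a continuous family of leafwise homotopy classes of paths from $y$ to $g(y)$, $y\in\mathcal T$, where $g$ is a diffeomorphism of $\mathcal T$, called the holonomy of the move.
\end{definition}

\begin{remark}\label{moves}
i) Moves form a group. Moves and the relations between them persist under round $0$- and $1$-surgeries, whose loci have codimension at least three in the leaves.

ii) On a circle, a move with trivial holonomy defines a foliated torus.

iii) On a line, a move $c$ with holonomy $y\mapsto y+1$ defines a closed transversal parametrized by $y\in\R/\Z$. If a move $\ell$ with trivial holonomy commutes with $c$, it defines a foliated torus over this transversal. One takes the loops $\ell(y)$, $0\le y\le1$, and closes up by the leafwise homotopy from $\ell(1)$ to $\ell(0)$ given by the commutation relation, spread over a short interval of the parameter.
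\end{remark}

\section{Simply connected Levi flat hypersurfaces}

Let $\mathcal G$ be the universal covering of $PSL_2(\R)$ and $\zeta$ a generator of its center. We write $y$ for the affine coordinate on $\mathbb{RP}_1$.

\begin{lemma}\label{words}
There are parabolic elements $x_1,\dots,x_p\in\mathcal G$, with fixed points on the universal covering of $\mathbb{RP}_1$, and words $m',r_1,\dots,r_p$ in them such that:

i) $x_1$ acts by $y\mapsto y+1$ and $m'$ by $y\mapsto\lambda y$;

ii) $r_1,\dots,r_{p-1}$ are the words $x_ix_jx_i(x_jx_ix_j)^{-1}$ associated to the edges of a tree with vertices $1,\dots,p$, and have value $1$;

iii) $r_p$ has exponent sum $1$ and value $\zeta$.
\end{lemma}

\begin{proof}
For $v\in\R^2\setminus\{0\}$, let $T_v$ be the lift with fixed points of the transvection $v'\mapsto v'+\det(v,v')v$. Put $x_1=T_{(1,0)}$. We have $gT_vg^{-1}=T_{gv}$ and $T_{-v}=T_v$. The values of the words in the $T_v$ with exponent sum zero form a noncentral normal subgroup, hence all of $\mathcal G$. So $m'$ and $r_p$ can be written with finitely many $T_v$.

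If $\det(v,v')=\pm1$, then $T_vT_{v'}v=\pm v'$, and therefore $T_vT_{v'}T_v=T_{v'}T_vT_{v'}$. Any two nonzero vectors are joined by a chain in which consecutive vectors have determinant $\pm1$. Join each letter to $x_1$ by such a chain of new letters.
\end{proof}

\begin{proposition}\label{sphere}
A sequence of round $0$- and $1$-surgeries, performed outside the two copies of $M_8$ in $L'$, transforms $L_0=L'\sqcup L''$ into $S^5$.
\end{proposition}

\begin{proof}
We denote by $X$ the trace of the surgeries performed so far and by $[S]$ the generator of $H_2(L'')$.

1) Identify the base of $L''$ analytically with $\mathbb{RP}_1$ and let $\mathcal T$ be a section. For each $i$, perform a round $0$-surgery on two parallel copies of $\mathcal T$, matching the point $y$ of the first with the point $x_i(y)$ of the second. Passing through the new handle is a move with holonomy $x_i$, which we also call $x_i$. The fundamental group of this component becomes the product of $\langle\zeta\rangle$ with the free group on the $x_i$. The group $H_2(X)$ is free on $[S]$ and $p$ new classes $X_i$.

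2) The words $r_1,\dots,r_p$ are moves with trivial holonomy. Perform round $1$-surgeries on their tori. This imposes the relations $r_j=1$ for $j<p$ and $r_p=\zeta$. The fundamental group of the component is then normally generated by $x_1$, and its first homology is $\Z x_1$.

The matrix of the exponent sums of the $x_i$ in the $r_j$ is unimodular, by ii) and iii) of Lemma \ref{words}. So the new $2$-cells create no cycles. Modulo $[S]$ and up to sign, the same matrix expresses the boundaries of the new $3$-cells in terms of the $X_i$. Hence $H_2(X)=\Z[S]$.

3) The word $\ell_0=[x_1,m'x_1m'^{-1}]$ has value $1$ in $\mathcal G$. Its loops are null-homologous and its torus represents a multiple of $[S]$. Letting the loop sweep out a suitable sphere in a leaf during a short interval of the parameter, we arrange that the torus represents $[S]$ itself. Perform the round $1$-surgery on it. Now $H_2(X)\cong\Z$, the isomorphism being the coefficient of the $2$-cell attached along $\ell_0$.

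4) By (\ref{susp}), the elements of $\Lambda\rtimes\langle m\rangle$ define moves on a line $\{(w_0,z_0)\}\times\R\subset A$. The words $x_1$ and $m'$ define moves on the line $\R\subset\mathcal T$. Perform a round $0$-surgery on the closed transversals defined by $c$ and $x_1$, matching the parameters $y\in\R/\Z$. Passing through the new handle identifies the two lines, and as moves $c=x_1$.

Since $c$ is null-homotopic in $L'$, we now have $\pi_1(X)=\Z$, generated by $m$. The new $2$-cell kills the class $x_1$, which had infinite order in homology. So $H_2(X)$ is unchanged.

5) The move
\[
\ell_1=(mcm^{-1})^{-1}(m'cm'^{-1})
\]
has trivial holonomy. It commutes with $c$: the first factor does because $\Lambda$ is abelian, and the second because $\ell_0=1$. Consider the torus given by Remark \ref{moves} iii). Its closing homotopy uses a disc bounded by $\ell_0$ exactly once, and the rest of the torus avoids the region inserted in 3). Its coefficient on the $2$-cell of $\ell_0$ is its intersection number with $S^1\times\{0\}\times S^2$ in that region, and is therefore $\pm1$. So it generates $H_2(X)$. Perform the round $1$-surgery on it. The loop $\ell_1$ is null-homologous, so again $H_2(X)\cong\Z$, now by the coefficient of the $2$-cell of $\ell_1$.

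6) The move $\ell_2=m^{-1}m'$ has trivial holonomy, and the relation $\ell_1=1$ says that it commutes with $c$. The closing homotopy of its torus uses a disc bounded by $\ell_1$ exactly once, so this torus generates $H_2(X)$. Perform the round $1$-surgery on it. Its $2$-cell kills $m$, and we obtain
\[
\pi_1(X)=1,\qquad H_2(X)=0 .
\]

Let $L$ be the final manifold. Seen from $L$, the handles of $X$ have index at least three, so $\pi_1(L)=1$. The exact sequence of the pair gives $H_1(X,L_0)=\Z$ and $H_2(X,L_0)=H_1(L_0)=\Z^2$. The relative cells have dimension at most three and Euler characteristic zero. Hence $H_3(X,L_0)=\Z$. It maps onto $H_2(L_0)=\Z$, and so isomorphically. Consequently $H^2(L_0)\to H^3(X,L_0)$ is onto. This map factors through $H^3(X,\partial X)$, so the first arrow of the exact sequence
\[
H^3(X,\partial X)\to H^3(X,L_0)\to H^3(L)\to H^4(X,\partial X)=H_2(X)=0
\]
is onto. Thus $H_2(L)=H^3(L)=0$, and $L\cong S^5$ by Theorem \ref{barden}.
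\end{proof}

\begin{theorem}\label{main}
Let $L$ be a closed simply connected $5$-manifold. The following are equivalent:

i) $W_3(L)=0$;

ii) $L$ admits a smooth Levi flat structure;

iii) $L$ is diffeomorphic to a $C^\infty$ Levi flat hypersurface in a complex threefold.

The hypersurface can be chosen analytic outside two compact leaves isomorphic to the Inoue surface $C$. In particular, $S^5$ is a smooth Levi flat hypersurface.
\end{theorem}

\begin{proof}
Clearly iii) implies ii). If ii) holds, then $w_2(L)$ is the reduction of $c_1(\xi)$, which gives i).

For i)$\implies$iii), start with the sphere. By Corollary \ref{start} and Propositions \ref{surgery} and \ref{sphere}, $S^5$ is a perforated manifold. Close its holes. By Remark \ref{tube} and Theorem \ref{barden} the result is still $S^5$, and Lemma \ref{embed} applies. For the other manifolds we make the following modifications before closing the holes.

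a) Replacing one copy of $M_8$ in $L'$ by $M_7$ preserves simple connectivity and adds $\Z$ to $H_2$, by (\ref{homC}).

The remaining modifications take place near a closed transversal $\mathcal T$ in the analytic part. As $\mathcal T$ lies in a ball, each is a connected sum with the manifold $M$ produced by the same modification of $S^5$. When round surgeries are used, $M$ is spin because $\det_\C\xi$ is trivial, and $M=\partial X$, where $X$ is the union of $B^6$ and the trace.

b) Perform a round $1$-surgery on the product of $\mathcal T$ with a small circle. Then $H_2(X)=H_3(X)=\Z$. The intersection form on $H_3(X)$ is skew, hence zero, and $H_2(M)=\Z^2$.

c) Let $n\geq2$. Perform a round $0$-surgery on two parallel copies of $\mathcal T$, matched by the identity. This gives a move $g$ with trivial holonomy. Then perform a round $1$-surgery on the torus formed by the loops $g(nt)$, $t\in\R/\Z$. Here $X$ is simply connected, $H_2(X)=\Z/n$ and $H_3(X)=0$. By duality $H_2(M)$ is an extension of $\Z/n$ by $\Z/n$. It has the form $T\oplus T$ by Theorem \ref{barden}, so it is $(\Z/n)^2$.

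d) Blow up the origin in an analytic CR chart $S^1\times B^4$ around $\mathcal T$. Then $M$ is the nontrivial $S^3$-bundle over $S^2$.

By Theorem \ref{barden}, a), b) and c) produce all simply connected spin $5$-manifolds, and a final use of d) produces the others with $W_3=0$. We conclude as for the sphere.
\end{proof}

\begin{corollary}
For every $n\geq2$, every finitely presented group is the fundamental group of a closed smooth Levi flat hypersurface of dimension $2n+1$.
\end{corollary}

\begin{proof}
In the perforated $S^5$, perform a round $0$-surgery as in c) for each generator. Every relator is then a move with trivial holonomy on $\mathcal T$; perform a round $1$-surgery on its torus. The cores of all the tubes are null-homotopic, so closing the holes does not change the fundamental group. This settles $n=2$. For larger $n$, take the product with $\mathbb{CP}_{n-2}$.
\end{proof}

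\begin{remark}
In Theorem \ref{main} the compact leaves separate $L$, so they are null-homologous. Hence no neighborhood of the hypersurfaces constructed there is K\"ahler.
\end{remark}

\end{document}
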